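# The Correlation Inequality for Unimodal Elliptical Distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** When a centered Gaussian vector is split into blocks, the probability that every block falls in a symmetric convex set grows as the cross-covariances are scaled up from zero. This is Royen's Gaussian correlation inequality. For elliptically contoured distributions the same statement has been known since 1972 if one of two blocks is a scalar, but for general blocks it has been available only for scale mixtures of normals. We prove it for every unimodal elliptical distribution, in all dimensions and for any number of blocks. This includes all log-concave elliptical laws, and all laws obtained from an arbitrary elliptical law by deleting two coordinates. The proof uses a local property of the Gaussian density, a sign pattern of its derivatives up to order four, which is shared by certain elliptical kernels and survives marginalization. We apply the result to simultaneous tests of partial correlations. Densities that are not unimodal remain outside its scope.

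## 1 Introduction

Lower bounds for the probability of an intersection of events are the basis of simultaneous inference, and they are also a standard tool in convex geometry and in the theory of small deviations. The most useful bounds identify a least favorable dependence structure, so that the actual structure need not be known.

For Gaussian variables and symmetric convex events, the least favorable structure is zero correlation. Khatri (1967) and Šidák (1967) proved this when one of two events involves a single variable. Das Gupta, Eaton, Olkin, Perlman, Savage and Sobel (1972) showed that normality is not needed in that case, since the result holds for every elliptically contoured distribution. The problem of replacing the single variable by a vector goes back to their paper. Its Gaussian case became known as the Gaussian correlation conjecture, and was settled by Royen (2014).

Royen's theorem passes to scale mixtures of normals by conditioning on the scale. Such mixtures cannot have lighter tails than every Gaussian, however. They exclude the uniform distribution on an ellipsoid, and also the joint null distribution of a set of sample correlations. To our knowledge, the problem for general blocks and general symmetric convex sets has been open for every elliptical law that is not such a mixture.

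We solve it here for all unimodal elliptical distributions. The method is local. At each point we collect the derivatives of a function up to order four in a symmetric matrix, and ask that this matrix has no more negative eigenvalues than it would have for a Gaussian density. This property leads to a convexity theorem in the scatter matrix, and the inequality follows from convexity and a sign symmetry. Royen's theorem is not used, but is recovered as a special case.

Section 2 reviews earlier results and states the main theorem. The local property is defined and studied in Section 3. The theorem is proved in Section 4, which also contains examples, and Section 5 gives an application to testing. Some tail estimates are collected in the Appendix.

## 2 Gaussian and elliptical correlation inequalities

Let $X=(X^{(1)},\ldots,X^{(k)})$ be a random vector in $\mathbb R^p$, where the block $X^{(i)}$ has dimension $p_i$. We write $P_\Sigma$ for the elliptically contoured distribution with density

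$$
|\Sigma|^{-1/2}\,g(x^T\Sigma^{-1}x),\tag{1}
$$

where the scatter matrix $\Sigma$ is positive definite with blocks $\Sigma_{ij}$. The distribution is *unimodal* if the generator $g$ is nonincreasing on $(0,\infty)$. Throughout,

$$
C=C_1\times\cdots\times C_k,\qquad C_i\subseteq\mathbb R^{p_i}\ \text{convex},\qquad C_i=-C_i .
$$

For $0\le\lambda\le1$, let $\Sigma_\lambda$ be obtained by multiplying all off-diagonal blocks by $\lambda$. For two blocks,

$$
\Sigma_\lambda=\begin{pmatrix}\Sigma_{11}&\lambda\Sigma_{12}\\ \lambda\Sigma_{21}&\Sigma_{22}\end{pmatrix}.
$$

The statement of interest is

$$
\lambda\mapsto P_{\Sigma_\lambda}(C)\quad\text{is nondecreasing on }[0,1].\tag{2}
$$

Das Gupta et al. (1972) prove (2) for every $g$ when $k=2$ and $p_2=1$. Fefferman, Jodeit, and Perlman (1972) show, also for every $g$, that the probability of a symmetric convex set cannot increase when a positive semidefinite matrix is added to $\Sigma$. This does not give (2), because $\Sigma_1-\Sigma_0$ is indefinite unless it is zero.

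In the Gaussian case $P_{\Sigma_0}(C)$ is the product of the marginal probabilities. Pitt (1977) obtained the resulting product inequality for planar sets, Schechtman, Schlumprecht, and Zinn (1998) for two ellipsoids, and Hargé (1999) when one set is an ellipsoid. Royen (2014) proved (2) for two arbitrary Gaussian blocks; see also Latała and Matlak (2017). Further proofs and extensions are due to Milman (2025), Nakamura and Tsuji (2025) and Courtade (2026). These arguments use Laplace transforms of multivariate gamma laws, Gaussian extremizers or Brownian motion, and do not apply to (1) in general.

Our main result is the following.

**Theorem 1.** *Assume that $g$ is nonincreasing. Let $\varepsilon$ be any random vector in $\{-1,1\}^k$, and let $\overline\Sigma$ be the matrix with blocks $\mathrm E(\varepsilon_i\varepsilon_j)\Sigma_{ij}$. Then*

$$
P_{\overline\Sigma}(C)\le P_\Sigma(C).\tag{3}
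$$

*In particular, (2) holds for every unimodal elliptical distribution.*

With $S_\varepsilon=\operatorname{diag}(\varepsilon_1I_{p_1},\ldots,\varepsilon_kI_{p_k})$ we have $\overline\Sigma=\mathrm E(S_\varepsilon\Sigma S_\varepsilon)$, so $\overline\Sigma$ is positive definite. To deduce (2) from (3), let $0\le\lambda'<\lambda\le 1$. Take $\varepsilon=(1,\ldots,1)$ with probability $\lambda'/\lambda$, and otherwise let its coordinates be independent fair signs. This turns $\Sigma_\lambda$ into $\Sigma_{\lambda'}$.

No assumption on the radial law is needed if two dimensions are left unused.

**Corollary 1.** *Let $U$ have any spherically symmetric distribution in $\mathbb R^N$, where $N\ge p+2$. If $A$ and $\overline A$ are $p\times N$ matrices with $AA^T=\Sigma$ and $\overline A\,\overline A^T=\overline\Sigma$, then*

$$
P(\overline AU\in C)\le P(AU\in C).
$$

Indeed, given $|U|=r>0$, the vector $AU$ has density (1) with $g(s)$ proportional to $(r^2-s)^{(N-p-2)/2}\,1(s<r^2)$, which is nonincreasing. The event $U=0$ contributes equally to both sides.

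The proof of Theorem 1 uses two classical results.

- If a function on $\mathbb R^a\times\mathbb R^b$ is log-concave, then so is its integral over $\mathbb R^b$ (Prékopa 1973).
- If a probability density on $\mathbb R$ is proportional to $e^{-f}$, with $f$ smooth and $f''>0$, then $\operatorname{Var}(\chi)\le \mathrm E(\chi'^2/f'')$ for every smooth $\chi$ of finite variance (Brascamp and Lieb 1976, Theorem 4.1).

## 3 The local Gaussian signature

### 3.1 Definition

Let $u$ be a smooth positive function on an open subset of $\mathbb R^d$, and fix a point $z$. For differential operators $D$ and $E$ with real constant coefficients, define

$$
\langle D,E\rangle_u=(DEu)(z).\tag{4}
$$

This is a symmetric bilinear form. We denote by $\mathcal P_j$ the space of such operators of order at most $j$, and by $1$ the identity operator.

**Definition.** The function $u$ has *Gaussian signature* if, at every point $z$,

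- (G1) the Hessian $\nabla^2\log u(z)$ is negative definite, and
- (G2) the form (4) is not negative definite on any subspace of $\mathcal P_2$ of dimension $d+1$.

We will also need another form of (G2). The space

$$
\mathcal N_u=\{L\in\mathcal P_1:\langle L,1\rangle_u=0\}
$$

has dimension $d$. It consists of the operators $L_b=b^T(\nabla-\nabla\log u(z))$ for $b\in\mathbb R^d$, and

$$
\langle L_b,L_{b'}\rangle_u=u(z)\,b^T\nabla^2\log u(z)\,b'.\tag{5}
$$

Thus (G1) says that the form is negative definite on $\mathcal N_u$. Since $\langle1,1\rangle_u>0$, the form is then nondegenerate on $\mathcal P_1$, and there is an orthogonal decomposition

$$
\mathcal P_2=\mathbb R1\oplus\mathcal N_u\oplus\mathcal R_u,\qquad
\mathcal R_u=\{D\in\mathcal P_2:\langle D,L\rangle_u=0\text{ for all }L\in\mathcal P_1\}.\tag{6}
$$

Given (G1), condition (G2) is therefore equivalent to

$$
\langle D,D\rangle_u\ge0\qquad\text{for all }D\in\mathcal R_u.\tag{7}
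$$

The form on $\mathcal R_u$ is a Schur complement: it is what remains of the second order operators when those of lower order have been partialled out. For a Gaussian density the three summands in (6) have the signs $+,-,+$, which explains the name.

The sign pattern itself is not new. For volume polynomials of simple polytopes it is expressed by the Hodge–Riemann relations in degrees one and two, due to McMullen (1993) and formulated with differential operators by Timorin (1999). The degree one relation is the basis of the theory of Brändén and Huh (2020). We borrow the formulation from this literature, but need none of its theorems.

### 3.2 Properties

Let $\phi$ and $\Phi$ be the standard normal density and distribution function. Put $J_{-1}=\phi$ and

$$
J_\nu(t)=\int_0^\infty\frac{s^\nu}{\nu!}\,\phi(t-s)\,\mathrm ds,\qquad\nu=0,1,2,
$$

so that $J_0=\Phi$ and $J_\nu'=J_{\nu-1}$. Write $Q_\Sigma(x)=\tfrac12x^T\Sigma^{-1}x$. We will establish four properties.

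1. Gaussian signature is preserved by invertible affine changes of variables.
2. If $u(z)$ and $v(z')$ have Gaussian signature, then so does $u(z)v(z')$ as a function of $(z,z')$.
3. The functions $J_0$, $J_1$ and $J_2$ have Gaussian signature on $\mathbb R$.
4. The function $(x,\rho)\mapsto J_2(\rho-Q_\Sigma(x))$ has Gaussian signature on $\mathbb R^{p+1}$.

Property 1 holds because such a change of variables acts on the operators by an automorphism that preserves products and orders.

For property 2, condition (G1) is immediate. If $D,E$ act on $z$ and $D',E'$ act on $z'$, then

$$
\langle DD',EE'\rangle_{uv}=\langle D,E\rangle_u\langle D',E'\rangle_v .
$$

By (6), the space $\mathcal P_2$ in the variables $(z,z')$ is therefore the orthogonal sum of

$$
\mathbb R1,\qquad\mathcal N_u,\qquad\mathcal N_v,\qquad\mathcal R_u,\qquad\mathcal R_v,\qquad\mathcal N_u\otimes\mathcal N_v .
$$

The last three summands make up $\mathcal R_{uv}$. The form is nonnegative on $\mathcal R_u$ and $\mathcal R_v$. On $\mathcal N_u\otimes\mathcal N_v$ it is the tensor product of two negative definite forms, which is positive definite. This gives (7).

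For property 3, put $T_\nu=(J_\nu')^2-J_\nu J_\nu''$. We first show that $T_\nu$ is positive and log-concave. Let $\nu\in\{1,2\}$ and $a(s)=s^\nu/\nu!$. Differentiation under the integral and integration by parts give

$$
J_\nu'(t)=\int_0^\infty a(s)(s-t)\phi(t-s)\,\mathrm ds=\int_0^\infty a'(r)\phi(t-r)\,\mathrm dr,
$$

$$
J_\nu''(t)=\int_0^\infty a'(r)(r-t)\phi(t-r)\,\mathrm dr .
$$

Hence $T_\nu(t)$ is the integral of $a(s)a'(r)(s-r)\phi(t-r)\phi(t-s)$ over $r,s>0$. Symmetrizing in $r$ and $s$,

$$
T_\nu(t)=\frac{\nu}{(\nu!)^2}\iint_{0<r<s}(s-r)^2(rs)^{\nu-1}\phi(t-r)\phi(t-s)\,\mathrm dr\,\mathrm ds .\tag{8}
$$

The integrand is log-concave in $(t,r,s)$ on a convex domain, so $T_\nu$ is positive and log-concave by Prékopa's theorem. In particular $J_1$ is log-concave, since $T_1>0$. For $\nu=0$ we have

$$
T_0(t)=\phi(t)\{\phi(t)+t\Phi(t)\}=\phi(t)J_1(t),\tag{9}
$$

which is again positive and log-concave.

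Now $(\log J_\nu)''=-T_\nu/J_\nu^2<0$, which is (G1). The matrix of the form in the basis $1,\partial,\partial^2$ is the Hankel matrix $H=(J_\nu^{(i+j)})_{0\le i,j\le2}$. Sylvester's identity, which may be checked by expanding both sides, gives

$$
J_\nu\det H=T_\nu T_\nu''-(T_\nu')^2\le0 .
$$

The leading $2\times2$ minor of $H$ equals $-T_\nu$. The Schur complement $\det H/(-T_\nu)$ is thus nonnegative, which is (7).

For property 4, we may assume by property 1 that $\Sigma=I$. At a point $(x_0,\rho_0)$, substitute $x=x_0+\xi$ and $\rho=\rho_0+\eta+x_0^T\xi$. The function becomes

$$
w(\xi,\eta)=\psi\big(t+\eta-\tfrac12|\xi|^2\big),\qquad\psi=J_2,\quad t=\rho_0-\tfrac12|x_0|^2,
$$

and it suffices to examine it at the origin. Below, $\psi$ and its derivatives are evaluated at $t$, and $\partial_a=\partial/\partial\xi_a$.

The Hessian of $\log w$ is $\operatorname{diag}\big(-(\psi'/\psi)I_p,\ (\log\psi)''\big)$, so (G1) holds. Derivatives of odd order in any $\xi_a$ vanish, and

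$$
\partial_\eta^jw=\psi^{(j)},\qquad
\partial_\eta^j\partial_a\partial_bw=-\delta_{ab}\psi^{(j+1)},
$$

$$
\partial_a\partial_b\partial_c\partial_ew=(\delta_{ab}\delta_{ce}+\delta_{ac}\delta_{be}+\delta_{ae}\delta_{bc})\psi''.
$$

It follows that $\mathcal P_2$ is the orthogonal sum of the following spaces.

- The span of $1,\partial_\eta,\partial_\eta^2$. By property 3 the form has one negative eigenvalue here.
- For each $a=1,\ldots,p$, the span of $\partial_a$ and $\partial_a\partial_\eta$. The determinant of the form is $\psi'\psi'''-(\psi'')^2=-T_1<0$, so it has one negative eigenvalue.
- The operators $D_A=\sum_{a,b}A_{ab}\partial_a\partial_b+(\operatorname{tr}A)\partial_\eta$, with $A$ symmetric. They satisfy $\langle D_A,\partial_\eta^j\rangle_w=0$ for all $j$, and
$$
\langle D_A,D_A\rangle_w=2\operatorname{tr}(A^2)\psi''=2\operatorname{tr}(A^2)\Phi(t)\ge0 .
$$

There are $p+1$ negative eigenvalues in total, which proves (G2).

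### 3.3 Marginalization

The next result is a second order analogue of Prékopa's theorem. We state it under growth conditions suited to our application.

Let $Y\subset\mathbb R^d$ be open and bounded. A smooth positive function $w(x,y)$ on $\mathbb R^n\times Y$ is called *tame* if there are positive constants $c$, $K$ and $K_\alpha$ such that, everywhere,

- (T1) $c\,e^{-K|x|^4}\le w\le K\,e^{-c|x|^4}$,
- (T2) $|\partial^\alpha w|\le K_\alpha(1+|x|)^{K_\alpha}w$ for every multi-index $\alpha$,
- (T3) $-\nabla^2\log w\succeq c\,e^{-K|x|^2}I$.

The derivatives are taken in all the variables $(x,y)$. We allow $n=0$, with $|x|=0$. Note that (T3) implies (G1).

**Theorem 2.** *Let $w$ be tame with $n\ge1$. Write $x=(t,x')$ and $z=(x',y)$, and put $u(z)=\int_{\mathbb R} w(t,z)\,\mathrm dt$. Then:*

*(i) $u$ is tame.*

*(ii) If $w$ has Gaussian signature, then so does $u$.*

*Proof.* Part (i) is proved in the Appendix, Section 7.1. It gives (G1) for $u$, so for part (ii) we must verify (7).

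Fix $z$ and $D\in\mathcal R_u$. Let $\partial_0=\partial/\partial t$, let $\mathcal P_1^+$ be the operators of order at most one in $(t,z)$, and let $\langle\cdot,\cdot\rangle_t$ be the form of $w$ at $(t,z)$. For fixed operators $E$ and $F$,

$$
\frac{\mathrm d}{\mathrm dt}\langle E,F\rangle_t=\langle\partial_0E,F\rangle_t=\langle E,\partial_0F\rangle_t .\tag{10}
$$

For every $E\in\mathcal P_1^+$ we have $\int\langle D,E\rangle_t\,\mathrm dt=0$. If $E$ acts only on $z$, this holds because $D\in\mathcal R_u$. If $E=\partial_0$, it follows from (10) and the decay of $w$ and its derivatives.

The form $\langle\cdot,\cdot\rangle_t$ is nondegenerate on $\mathcal P_1^+$. There is therefore a unique $L=L(t)\in\mathcal P_1^+$, depending smoothly on $t$, such that

$$
\langle L(t),E\rangle_t=-\int_{-\infty}^t\langle D,E\rangle_s\,\mathrm ds=\int_t^\infty\langle D,E\rangle_s\,\mathrm ds,\qquad E\in\mathcal P_1^+.\tag{11}
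$$

For each $t$ we regard $L(t)$ as an operator with constant coefficients. Thus $\partial_0L$ denotes a product of two such operators, while $\dot L\in\mathcal P_1^+$ is obtained by differentiating the coefficients with respect to $t$.

Put $G=D+\partial_0L+\dot L$. Differentiating (11) gives $\langle G,E\rangle_t=0$ for all $E\in\mathcal P_1^+$. Hence $G\in\mathcal R_w$ at $(t,z)$, and (7) for $w$ yields

$$
\langle G,G\rangle_t\ge0 .\tag{12}
$$

Taking $E=\partial_0$ in (11) gives $\langle\partial_0L,1\rangle_t=-\langle D,1\rangle_t$. Together with $\langle G,1\rangle_t=0$, this shows that $\langle\dot L,1\rangle_t=0$. Thus $\dot L\in\mathcal N_w$, and

$$
\langle\dot L,\dot L\rangle_t\le0 .\tag{13}
$$

Now define $R(t)=2\langle D,L\rangle_t+\langle\partial_0L,L\rangle_t$. By (10),

$$
R'(t)=2\langle D,\partial_0L\rangle_t+2\langle D,\dot L\rangle_t+\langle\partial_0L,\partial_0L\rangle_t+2\langle\partial_0L,\dot L\rangle_t .
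$$

Expanding $\langle G,G\rangle_t$ and using (12) and (13), we obtain

$$
\langle D,D\rangle_t+R'(t)=\langle G,G\rangle_t-\langle\dot L,\dot L\rangle_t\ge0 .
$$

We check in Section 7.1 that $R(t)\to0$ as $t\to\pm\infty$. Integration then gives $\langle D,D\rangle_u=\int\langle D,D\rangle_t\,\mathrm dt\ge0$. ∎

## 4 Comparing elliptical probabilities via the signature

### 4.1 Smoothed probabilities

Fix vectors $a_1,\ldots,a_m\in\mathbb R^p$. For $y=(h_1,\ldots,h_m,\rho)\in\mathbb R^{m+1}$ and $\nu=0,1,2$, define

$$
V_\nu(y;\Sigma)=|\Sigma|^{-1/2}\int_{\mathbb R^p}J_\nu\big(\rho-Q_\Sigma(x)\big)\prod_{j=1}^m\Phi(h_j-a_j^Tx)\,\mathrm dx .\tag{14}
$$

Up to the factor $|\Sigma|^{-1/2}$, the function $V_0$ is a smoothed volume of the intersection of an ellipsoid with a polyhedron. The integrands and all their derivatives are $O(e^{-c|x|^4})$, locally uniformly in $(y,\Sigma)$. We may therefore differentiate under the integral and integrate by parts.

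**Proposition 1.** *For fixed $\Sigma$, and as functions of $y$, $V_0$ satisfies (G1) and $V_2$ has Gaussian signature.*

*Proof.* Restrict $y$ to a bounded open set. The integrands in (14) are then tame as functions of $(x,y)$; see the Appendix, Section 7.2.

In the variables $x$, $\rho$ and $h_j-a_j^Tx$, $j=1,\ldots,m$, the integrand of $V_2$ is a product of functions of disjoint groups of variables. It has Gaussian signature by properties 1–4. Now integrate out the coordinates of $x$ one at a time, using Theorem 2(i) for $V_0$ and both parts of Theorem 2 for $V_2$. ∎

The three functions are linked by two differential identities. Let $\Delta$ be a symmetric matrix, put $\Sigma(\tau)=\Sigma+\tau\Delta$, and define

$$
B=\frac12\sum_{i,j=1}^m(a_i^T\Delta a_j)\,\frac{\partial^2}{\partial h_i\,\partial h_j}.
$$

Wherever $\Sigma(\tau)$ is positive definite,

$$
\partial_\rho V_{\nu+1}=V_\nu,\qquad\partial_\tau V_\nu=BV_{\nu+1},\qquad\nu=0,1.\tag{15}
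$$

The first identity is clear. The second is an elliptical version of the identity of Plackett (1954); compare Joag-Dev, Perlman, and Pitt (1983). To verify it, write $\Lambda=\Sigma(\tau)^{-1}$ and evaluate each $J$ at $\rho-Q_{\Sigma(\tau)}(x)$. Then

$$
\begin{aligned}
\partial_\tau\big\{|\Sigma(\tau)|^{-1/2}J_\nu\big\}
&=\tfrac12|\Sigma(\tau)|^{-1/2}\big\{x^T\Lambda\Delta\Lambda x\,J_{\nu-1}-\operatorname{tr}(\Lambda\Delta)J_\nu\big\}\\
&=\tfrac12|\Sigma(\tau)|^{-1/2}\operatorname{tr}\big(\Delta\nabla_x^2J_{\nu+1}\big).
\end{aligned}
$$

Two integrations by parts move $\tfrac12\operatorname{tr}(\Delta\nabla_x^2)$ onto the product in (14), where it acts as $B$.

### 4.2 Convexity in the scatter matrix

**Theorem 3.** *For each $\theta\in(0,\infty)^{m+1}$, the maximum*

$$
M_\theta(\Sigma)=\max_{y\in\mathbb R^{m+1}}\big\{\log V_0(y;\Sigma)-\theta^Ty\big\}\tag{16}
$$

*is attained at the unique solution of $\nabla_y\log V_0=\theta$, and $M_\theta$ is a convex function on the positive definite matrices.*

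*Proof.* For $s>0$ we have $\Phi(t)\le e^{st+s^2/2}$. Applying this to each factor in (14) gives $V_0(y;\Sigma)\le K(\sigma,\Sigma)e^{\sigma^Ty}$ for every $\sigma\in(0,\infty)^{m+1}$.

Fix $0<\delta<\min_j\theta_j$, and use the finitely many $\sigma$ with $\sigma_j=\theta_j\pm\delta$. This shows that the expression in (16) is at most a constant minus $\delta\sum_j|y_j|$, so the maximum is attained. By Proposition 1 the Hessian is negative definite. The critical point is therefore unique, and it depends smoothly on $\Sigma$ by the implicit function theorem.

Let $y(\tau)$ be the maximizer for $\Sigma(\tau)=\Sigma+\tau\Delta$, and put $M(\tau)=M_\theta(\Sigma(\tau))$. We must show that $M''\ge0$. All functions and forms below are evaluated at $(y(\tau);\Sigma(\tau))$, and $\mathrm d/\mathrm d\tau$ is the total derivative along this curve. Define

$$
c=-\frac{\mathrm d}{\mathrm d\tau}\log V_0,\qquad L=y'(\tau)^T\nabla_y+c\in\mathcal P_1,\qquad D=B+\partial_\rho L\in\mathcal P_2 .
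$$

By (15), every fixed operator $E$ in the variables $y$ satisfies

$$
\Big(\frac{\mathrm d}{\mathrm d\tau}+c\Big)(EV_\nu)=EBV_{\nu+1}+ELV_\nu=EDV_{\nu+1},\qquad\nu=0,1.\tag{17}
$$

Since $\nabla_yV_0=\theta V_0$ along the curve, $EV_0$ is a constant multiple of $V_0$ there for every $E\in\mathcal P_1$. For such $E$ and $\nu=0$, the left side of (17) vanishes by the choice of $c$. Using $V_1=\partial_\rho V_2$, we conclude that

$$
\langle D,\partial_\rho E\rangle_{V_2}=EDV_1=0\qquad\text{for all }E\in\mathcal P_1 .\tag{18}
$$

Because $y(\tau)$ is a critical point, $M'=BV_1/V_0$. Apply (17) with $E=B$ and $\nu=1$, and then (18) with $E=L$. This gives

$$
M''=\frac1{V_0}\Big(\frac{\mathrm d}{\mathrm d\tau}+c\Big)(BV_1)=\frac{\langle B,D\rangle_{V_2}}{V_0}=\frac{\langle D,D\rangle_{V_2}}{V_0}.\tag{19}
$$

It remains to determine the sign of $\langle D,D\rangle_{V_2}$. Since $\partial_\rho^2V_2=V_0$,

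$$
\langle\partial_\rho E,\partial_\rho F\rangle_{V_2}=\langle E,F\rangle_{V_0},\qquad E,F\in\mathcal P_1 .
$$

By (G1) for $V_0$, the form of $V_2$ is therefore negative definite on $\partial_\rho\mathcal N_{V_0}$, which is a subspace of $\mathcal P_2$ of dimension $m+1$. By (18), $D$ is orthogonal to this subspace.

If $\langle D,D\rangle_{V_2}$ were negative, adjoining $D$ would produce a negative definite subspace of dimension $m+2$. This contradicts (G2) for $V_2$, which is a function of $m+1$ variables. Hence $M''\ge0$. ∎

The last step has the form of a mixed Hodge–Riemann relation (Timorin 1999), since $D$ is orthogonal to $\partial_\rho\mathcal P_1$ rather than to $\mathcal P_1$. This accommodates the shift from $\nu$ to $\nu+1$ in (15), which does not occur in the Gaussian case.

### 4.3 Proof of Theorem 1

Assume first that each $C_i$ is defined by finitely many inequalities $|a^Tx^{(i)}|\le1$. Then

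$$
C=\{x:a_j^Tx\le1,\ j=1,\ldots,m\},
$$

where each $a_j$ is supported in one block, and the indices come in pairs $j,j^*$ with $a_{j^*}=-a_j$.

For $e\in\{-1,1\}^k$, let $y^e$ be obtained from $y$ by interchanging $h_j$ and $h_{j^*}$ for all pairs that belong to blocks with $e_i=-1$. The substitution $x\mapsto S_ex$ in (14) gives

$$
V_0(y;S_e\Sigma S_e)=V_0(y^e;\Sigma).\tag{20}
$$

Fix $y$ with $h_j=h_{j^*}$ for all $j$, and set $\theta=\nabla_y\log V_0(y;\Sigma)$. All coordinates of $\theta$ are positive, since $\Phi'>0$. Equation (20) with $e=(-1,\ldots,-1)$ shows that $V_0(\,\cdot\,;\Sigma)$ is invariant under interchanging all pairs at once. Consequently $\theta_j=\theta_{j^*}$ for all $j$.

The linear term in (16) is thus unchanged by every one of the interchanges, and (20) gives

$$
M_\theta(S_e\Sigma S_e)=M_\theta(\Sigma)\qquad\text{for every }e .
$$

The matrix $\overline\Sigma$ is a convex combination of the matrices $S_e\Sigma S_e$, so $M_\theta(\overline\Sigma)\le M_\theta(\Sigma)$ by Theorem 3. By the choice of $\theta$, the point $y$ is the maximizer in (16) for $\Sigma$. Therefore

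$$
\log V_0(y;\overline\Sigma)\le\theta^Ty+M_\theta(\overline\Sigma)\le\theta^Ty+M_\theta(\Sigma)=\log V_0(y;\Sigma).\tag{21}
$$

Next we remove the smoothing. Let $r>0$ and $n\ge1$. Apply (21) with $a_j$ replaced by $na_j$ and $\Sigma$ by $\Sigma/n$, at $h_j=n$ and $\rho=nr$. After cancelling $n^{p/2}$, it says that

$$
|\Sigma|^{-1/2}\int\Phi\big(n\{r-Q_\Sigma(x)\}\big)\prod_{j=1}^m\Phi\big(n\{1-a_j^Tx\}\big)\,\mathrm dx
$$

does not increase when $\Sigma$ is replaced by $\overline\Sigma$. The integrand is bounded by the integrable function $1(Q_\Sigma\le r)+\Phi(r-Q_\Sigma)$. Letting $n\to\infty$, we get

$$
|\overline\Sigma|^{-1/2}\operatorname{vol}\big(C\cap\{Q_{\overline\Sigma}\le r\}\big)\le|\Sigma|^{-1/2}\operatorname{vol}\big(C\cap\{Q_\Sigma\le r\}\big).\tag{22}
$$

Now let the $C_i$ be arbitrary nonempty symmetric convex sets. By the bipolar theorem, the closure of $C_i$ is a countable intersection of sets $\{|a^Tx^{(i)}|\le1\}$. The boundary of a convex set has volume zero. Hence (22) extends to $C$ by a decreasing limit.

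Finally, write $g(s)=\int_0^\infty1\{g(s)>v\}\,\mathrm dv$. Since $g$ is nonincreasing and (1) is integrable, the set $\{s>0:g(s)>v\}$ is, for $v>0$, either empty or a bounded interval with left endpoint $0$. Call its length $2r(v)$. Integrating (22) with $r=r(v)$ over $v$ gives (3). ∎

### 4.4 Examples

**Light tails.** Theorem 1 applies to the power exponential laws, $g(s)\propto\exp(-s^\beta)$ with $\beta>1$, and to the Pearson type II laws, $g(s)\propto(1-s)^\beta\,1(s<1)$ with $\beta\ge0$. None of these is a scale mixture of normals. More generally it applies to every log-concave elliptical density, because an even log-concave function is nonincreasing along rays from the origin.

**Two cylinders and a ball.** Let $E_1$ and $E_2$ be subspaces of $\mathbb R^N$ with $p=\dim E_1+\dim E_2\le N$, and let $C_i\subseteq E_i$ be symmetric and convex. Consider the part of the unit ball that lies in both cylinders $C_i+E_i^\perp$. As one cylinder is rotated about the origin, the volume of this set is smallest when $E_1\perp E_2$.

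To see this, project a uniform point of the ball on orthonormal bases of $E_1$ and $E_2$. If $E_1\cap E_2=\{0\}$, the resulting vector has density (1) with $g(s)\propto(1-s)^{(N-p)/2}\,1(s<1)$ and $\Sigma_{ii}=I$, so Theorem 1 applies. The remaining positions follow by continuity of the volume.

**The product bound.** Take $g$ Gaussian and $\Sigma_{11}=\Sigma_{22}=I$, $\Sigma_{12}=\lambda I$. Letting $\lambda\uparrow1$ gives Royen's inequality $\gamma(C_1\cap C_2)\ge\gamma(C_1)\gamma(C_2)$ for the standard Gaussian measure $\gamma$.

For other generators, $P_{\Sigma_0}(C)$ cannot in general be replaced by a product. Let $X$ be uniform on the unit disc. The events $|X_1|>0.8$ and $|X_2|>0.8$ are disjoint and have a common probability $q>0$. The probability that neither occurs is $1-2q$, which is less than $(1-q)^2$.

## 5 Testing partial correlations in blocks

Suppose that we wish to test whether a response is related to any of $k$ groups of covariates, after adjusting for a set of controls. Under the null hypothesis the response vector is $Z\beta+e\in\mathbb R^n$. Here $Z$ is a fixed matrix of rank $q$ that includes an intercept, and $e$ is spherically symmetric with no atom at the origin. The standard normal linear model is a special case.

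Let $u_1,\ldots,u_p$ be the residuals of the fixed covariates after regression on $Z$, scaled to unit length, and assume that they are linearly independent. The corresponding unit residual $U$ of the response is uniform on the unit sphere of a space of dimension $N=n-q$. The sample partial correlations are $\widehat r_j=u_j^TU$, and their scatter matrix is $\Sigma=(u_i^Tu_j)$.

Partition $\widehat r$ according to the groups, and accept the hypothesis for group $i$ when $\widehat r^{(i)}\in C_i$. The set $C_i$ may be defined by a largest absolute correlation, a quadratic form or any other norm. Since $\widehat r$ is bounded, it is not a scale mixture of normals. Corollary 1 nevertheless gives a finite sample bound.

**Corollary 2.** *Assume that $N\ge p+2$. Let $U_i$ be uniform on the unit sphere of $\mathbb R^{p_i}$, and put $F_i(s)=P(\sqrt s\,\Sigma_{ii}^{1/2}U_i\in C_i)$. Let $(W_1,\ldots,W_k,W_0)$ be Dirichlet distributed with parameters $p_1/2,\ldots,p_k/2,(N-p)/2$. Under the null hypothesis,*

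$$
P\big(\widehat r^{(i)}\in C_i\text{ for all }i\big)\ \ge\ \mathrm E\prod_{i=1}^kF_i(W_i),\tag{23}
$$

*with equality when residuals from different groups are orthogonal.*

*Proof.* By Corollary 1, the probability is at least its value for the block diagonal matrix $\Sigma_0$. Split a uniform point on the unit sphere of $\mathbb R^N$ into blocks of sizes $p_1,\ldots,p_k,N-p$. The squared lengths of the blocks have the stated Dirichlet distribution. Their directions are uniform, mutually independent, and independent of the lengths. Conditioning on the lengths gives the right side of (23). ∎

If the right side of (23) is calibrated to $1-\alpha$, the probability of any rejection under the null hypothesis is at most $\alpha$, whatever the correlations between the groups. The bound is the best possible one that uses only the matrices $\Sigma_{ii}$.

## 6 Conclusion and outlook

We have shown that the correlation inequality for symmetric convex sets, in its monotone form, holds for all unimodal elliptical distributions. There is no restriction on the number or size of the blocks, on the rank of the cross-covariances, or on the shape of the symmetric convex sets.

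We have not proved (2) for generators that fail to be monotone. By conditioning on the radius, the statement for all generators reduces to Corollary 1 with $N=p$ and $U$ uniform on the sphere. Our argument needs $N\ge p+2$. A similar gap of two dimensions between balls and spheres appears in the work of Bezdek and Connelly (2002) on the Kneser–Poulsen problem.

The obstacle is the use of (G1) for $V_0$ in Theorem 3. The spherical measure of a polyhedron need not be log-concave in the positions of its faces. On the unit circle, for instance, $P(|U_1|\le h)=(2/\pi)\arcsin h$, whose logarithm is convex near $h=1$. The cases $N=p$ and $N=p+1$ will therefore need a different argument.

## 7 Appendix

In this section $c$ and $K$ denote positive constants whose values may change from line to line.

### 7.1 Tail estimates for Theorem 2

We first prove part (i). Since

$$
t^4+|x'|^4\le|x|^4\le2(t^4+|x'|^4),
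$$

condition (T1) for $w$ gives (T1) for $u$. By (T1) and (T2) we may differentiate under the integral.

Let $\mathrm E_z$ and $P_z$ refer to the probability density $t\mapsto w(t,z)/u(z)$. This density is at most $K\exp(K|x'|^4-ct^4)$. If the constant $A$ is large enough, it is therefore at most $e^{-ct^4/2}$ for $|t|\ge A(1+|x'|)$. After increasing $A$ if necessary, we have

$$
P_z\{|t|\le A(1+|x'|)\}\ge\tfrac12,\qquad\mathrm E_z|t|^j\le K_j(1+|x'|)^j\quad(j\ge1).\tag{24}
$$

Condition (T2) for $u$ follows from $\partial^\alpha u/u=\mathrm E_z(\partial^\alpha w/w)$ and the moment bound in (24).

For (T3), put $f=-\log w$, and let $\partial_b$ be the derivative along a unit vector $b$ in the variables $z$. The Brascamp–Lieb inequality gives

$$
-\partial_b^2\log u=\mathrm E_z(\partial_b^2f)-\operatorname{Var}_z(\partial_bf)\ \ge\ \mathrm E_z\Big\{\partial_b^2f-\frac{(\partial_0\partial_bf)^2}{\partial_0^2f}\Big\}.
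$$

The expression in braces is the minimum over $s\in\mathbb R$ of the quadratic form $\nabla^2f$ at the vector $(s,b)$. By (T3) for $w$, it is at least $c\,e^{-K(t^2+|x'|^2)}$. The first bound in (24) now gives $-\partial_b^2\log u\ge c\,e^{-K|x'|^2}$, which is (T3) for $u$.

It remains to show that $R(t)\to0$. Here $z$ and $D$ are fixed, and constants may depend on them.

The function $w(\cdot,z)$ is positive, log-concave and integrable. Hence there is $\kappa>0$ such that $w(s,z)\le w(t,z)e^{-\kappa(s-t)}$ whenever $s\ge t$ and $t$ is large, and there is a corresponding bound at $-\infty$. Use the second integral in (11) as $t\to\infty$, and the first as $t\to-\infty$. By (T2), for each fixed $E\in\mathcal P_1^+$ and all large $|t|$,

$$
|\langle L(t),E\rangle_t|\le K(1+|t|)^Kw(t,z).\tag{25}
$$

Write $L(t)=b_0+b^T(\nabla-\nabla\log w)$, with the gradient of $\log w$ in all variables evaluated at $(t,z)$. By (5),

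$$
\langle L,1\rangle_t=b_0w,\qquad\langle L,\partial_i-\partial_i\log w\rangle_t=w\,(\nabla^2\log w\;b)_i .
$$

Together with (25), (T2) and (T3), this shows that the coefficients of $L(t)$ are $O(e^{Kt^2})$. One more application of (T2) and (T1) gives

$$
|R(t)|\le Ke^{Kt^2}w(t,z)\le Ke^{Kt^2-ct^4}\longrightarrow0 .
$$

### 7.2 Tameness of the integrands in (14)

Write $\phi(t-s)=\phi(t)e^{ts-s^2/2}$ in the definition of $J_\nu$ and in (8). Rescale the integration variables by $1/|t|$ and let $t\to-\infty$. Together with (9), and with positivity and continuity on compact intervals, this shows that for any fixed $t_0$ and $\nu=0,1,2$,

$$
J_\nu(t)\asymp\frac{\phi(t)}{(1+|t|)^{\nu+1}},\qquad T_\nu(t)\asymp\frac{\phi(t)^2}{(1+|t|)^{2\nu+2}},\qquad t\le t_0 .\tag{26}
$$

Here $\asymp$ means that the ratio is bounded above and below by positive constants.

Put $\kappa_\nu=-(\log J_\nu)''=T_\nu/J_\nu^2$. Each derivative of $J_\nu$ is either a $J_\mu$ of lower index or a polynomial times $\phi$. Hence, for $t\le t_0$,

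$$
\kappa_\nu\ge c,\qquad J_\nu'/J_\nu\ge c,\qquad|J_\nu^{(j)}|\le K_j(1+|t|)^jJ_\nu .\tag{27}
$$

For $s\ge0$ we have $\tfrac12\le\Phi(s)\le1$ and $T_0(s)\ge\phi(s)J_1(0)$. Combining this with (26) and (27) for $s\le0$, we obtain on the whole real line

$$
\Phi(s)\ge ce^{-s^2},\qquad\kappa_0(s)\ge ce^{-s^2},\qquad|\Phi^{(j)}(s)|\le K_j(1+|s|)^j\Phi(s).\tag{28}
$$

Let $y$ range over a bounded set, and let $w(x,y)$ be the integrand in (14). Then $t=\rho-Q_\Sigma(x)$ is bounded above and $1+|t|\asymp1+|x|^2$. The arguments $s_j=h_j-a_j^Tx$ satisfy $|s_j|\le K(1+|x|)$. Conditions (T1) and (T2) now follow from (26)–(28) and the chain rule.

The second derivative of $-\log w$ along a direction $(\xi,\zeta,\eta)$ in the variables $(x,h,\rho)$ equals

$$
\frac{J_\nu'(t)}{J_\nu(t)}\,\xi^T\Sigma^{-1}\xi+\kappa_\nu(t)\,(\eta-x^T\Sigma^{-1}\xi)^2+\sum_{j=1}^m\kappa_0(s_j)(\zeta_j-a_j^T\xi)^2 .
$$

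By (27) and (28), this is at least $ce^{-K|x|^2}S$, where

$$
S=|\xi|^2+(\eta-x^T\Sigma^{-1}\xi)^2+\sum_{j=1}^m(\zeta_j-a_j^T\xi)^2 .
$$

Since $|\xi|^2+|\zeta|^2+\eta^2\le K(1+|x|^2)S$, condition (T3) follows.
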